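\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\loss{\operatorname{loss}}
\newcommand\spa{\operatorname{sp}}
\newcommand\F{\mathbb F}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{QUE}{Question}

\begin{document}
\title{Path-width of submodular functions is fixed-parameter tractable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an oracle for a nonnegative integer-valued submodular function $f$ on the subsets of an $n$-element set, we look for an ordering $v_1,\ldots,v_n$ of the set with $f(\{v_1,\ldots,v_i\})\le k$ for all $i$. We present a deterministic algorithm that finds such an ordering, if there is one, in time $2^{O(k^5)}n^{O(1)}$. The function need not be symmetric.

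Jeong, Kim, and Oum gave a fixed-parameter algorithm for subspace arrangements over a fixed finite field and asked for one for matroids given by an independence oracle. Our theorem answers their question. It also shows that directed path-width and directed cutwidth are fixed-parameter tractable. The main ingredient is that the absence of such an ordering is always witnessed by $2^{O(k^4)}$ elements. From this we also deduce that matroids of path-width at most $k$ have finitely many excluded minors, with no assumption of representability.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The cost of decoding a linear code on a trellis depends on the order of its coordinates. Massey~\cite{Massey} called the search for a good order the ``art of trellis decoding''. Kashyap~\cite{Kashyap} identified this task with computing the path-width of a matroid and proved that it is NP-hard. It is one of several layout problems in which the cost of a cut is submodular.

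Let $V$ be an $n$-element set. A function $f:2^V\to\mathbb Z_{\ge0}$ is \emph{submodular} if $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ for all $X,Y\subseteq V$. A \emph{linear layout} is an ordering $v_1,\ldots,v_n$ of $V$, and its \emph{width} is $\max_{0\le i\le n}f(\{v_1,\ldots,v_i\})$. The \emph{path-width} of $f$ is the least width of a linear layout. We study the following problem.
\begin{description}
\item[Input] An oracle for a submodular function $f:2^V\to\mathbb Z_{\ge0}$, an integer $k\ge0$.
\item[Parameter] $k$.
\item[Problem] Find a linear layout of width at most $k$, or report that there is none.
\end{description}
Nagamochi~\cite{Nagamochi}, extending work of Tamaki~\cite{Tamaki} on digraphs, solved it in time $n^{O(k)}$.

Fixed-parameter algorithms have needed additional structure. Building on Bodlaender and Kloks~\cite{BK}, Jeong, Kim, and Oum~\cite{JKO} gave one for subspace arrangements over a fixed finite field, and hence for matroids represented over such a field. Choi, Korhonen, and Oum~\cite{CKO} reduced its cubic running time on matroids to quadratic time plus the cost of Gaussian elimination. Both algorithms enumerate the subspaces of a space of bounded dimension, so the field must be finite. Question~1 of~\cite{JKO} asks for a fixed-parameter algorithm for matroids given by an independence oracle. Korhonen and Oum~\cite{KO} recently settled the analogous question for \emph{branch-width}, for all symmetric submodular functions. To our knowledge the question for path-width has remained open.

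\subsection*{Our contribution}
We show that submodularity alone is enough.

\begin{THM}\label{thm:main}
There is a deterministic algorithm that, given an integer $k\ge0$ and an oracle for a submodular function $f:2^V\to\mathbb Z_{\ge0}$ with $\abs V=n$, finds a linear layout of width at most $k$ or correctly reports that there is none, in time $2^{O(k^5)}n^{O(1)}$.
\end{THM}

An oracle call or an arithmetic operation on values of $f$ counts as one step. Theorem~\ref{thm:main} answers Questions~1 and~2 of~\cite{JKO}, and it extends the main theorem of~\cite{JKO} to all fields, with a number of field operations that does not depend on the field. Over a fixed finite field, the algorithms of~\cite{JKO,CKO} remain faster than ours.

\subsection*{Extension to digraphs}
Since $f$ need not be symmetric, Theorem~\ref{thm:main} applies to directed path-width and directed cutwidth. These parameters were known to be fixed-parameter tractable on special classes such as semi-complete digraphs~\cite{FP}. For general digraphs, the previous algorithms that we know of take time $n^{O(k)}$~\cite{Tamaki,Nagamochi}.

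\subsection*{Small obstructions}
For $W\subseteq V$, the \emph{projection} of $f$ to $W$ is the function $f_W(X)=\min\{f(Z):Z\cap W=X\}$ on the subsets of $W$. Its path-width is at most that of $f$. Our algorithm rests on the following structural theorem.

\begin{THM}\label{thm:witness}
There is a number $N=2^{O(k^4)}$ with the following property. If a submodular function $f:2^V\to\mathbb Z_{\ge0}$ has path-width larger than $k$, then so does $f_W$ for some $W\subseteq V$ with $\abs W\le N$.
\end{THM}

Kant\'e, Kim, Kwon, and Oum~\cite{KKKO} proved that, for a finite field $\F$, each $\F$-representable excluded minor for path-width at most $k$ has at most $2^{\abs\F^{O(k^2)}}$ elements. They noted that for general matroids even finiteness was unknown; see~\cite{Kalampakas} for recent work on $k=2$. We obtain a bound for all matroids, as Geelen, Gerards, Robertson, and Whittle~\cite{GGRW} did for branch-width.

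\begin{THM}\label{thm:minors}
Every excluded minor for the class of matroids of path-width at most $k$ has at most $2^{O(k^5)}$ elements.
\end{THM}

\subsection*{Proof overview}
Call a set reachable if it can be built from $\emptyset$, one element at a time, without $f$ exceeding $k$. We first prove a Helly-type theorem: if every $5^{k(k+1)}$ elements lie in a common reachable set, then $V$ is reachable. The reason is that, among many reachable sets each missing a different element, one can be enlarged by copying part of the layout of another. Theorem~\ref{thm:witness} then follows by induction on the minimum value of $f$.

For the algorithm, we put weights on $V$ and lay out all but a small fraction of the weight. For this it is enough to guess an \emph{early} element of the layout instead of its first element, and a short list of guesses suffices. Reweighting in the manner of Clarkson~\cite{Clarkson}, combined with Theorem~\ref{thm:witness}, turns this approximation into an exact algorithm.

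Section~\ref{sec:prelim} collects basic lemmas. Section~\ref{sec:closed} proves the Helly-type theorem and Section~\ref{sec:witness} proves Theorem~\ref{thm:witness}. The algorithm is in Section~\ref{sec:alg}. Sections~\ref{sec:matroid} and~\ref{sec:digraph} treat matroids and digraphs, and Section~\ref{sec:disc} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Throughout, $f:2^V\to\mathbb Z_{\ge0}$ is submodular and $k\ge0$ is an integer. We write $X+v$ for $X\cup\{v\}$ and $X-v$ for $X-\{v\}$.

\subsection{Intervals and minimizers}
For $S\subseteq T\subseteq V$, let $[S,T]=\{Z:S\subseteq Z\subseteq T\}$ and let $\kappa(S,T)$ be the minimum of $f$ on $[S,T]$. A set attaining it is a \emph{minimizer} of $[S,T]$. Minimizers are closed under union and intersection, so there are a smallest and a largest one. A minimizer of a rational submodular function given by an oracle can be found in strongly polynomial time~\cite{IFF,Schrijver}.

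We write $S\to T$ if $T$ can be obtained from $S$ by adding one element at a time so that all sets on the way, including $S$ and $T$, have value at most $k$. Thus $f$ has path-width at most $k$ if and only if $\emptyset\to V$.

A statement about $f$ applies to an interval $[S,T]$ through the function $X\mapsto f(S\cup X)$ on the subsets of $T-S$. Applied to $X\mapsto f(V-X)$, it yields its \emph{dual}, in which inclusions are reversed.

The first lemma is the uncrossing argument behind~\cite{Tamaki,Nagamochi}.

\begin{LEM}\label{lem:uncross}
Let $Z$ be a minimizer of $[S,T]$. Then $f(Q\cup Z)\le f(Q)$ for all $Q\supseteq S$, and $f(Q\cap Z)\le f(Q)$ for all $Q\subseteq T$. Consequently, $A\to B$ implies $A\cup Z\to B\cup Z$ if $A\supseteq S$, and it implies $A\cap Z\to B\cap Z$ if $B\subseteq T$.
\end{LEM}
\begin{proof}
If $Q\supseteq S$, then $Q\cap Z\in[S,T]$, so $f(Q\cup Z)\le f(Q)+f(Z)-f(Q\cap Z)\le f(Q)$. The other inequality is dual.
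\end{proof}

\begin{LEM}\label{lem:basis}
If $S\subseteq T\subseteq T'$ and $\kappa(S,T)>k$, then $\kappa(S,T'-R)>k$ for some $R\subseteq T'-T$ with $\abs R\le k+1$.
\end{LEM}
\begin{proof}
Start with $R=\emptyset$. While $\kappa(S,T'-R)\le k$, the smallest minimizer of $[S,T'-R]$ has an element outside $T$. Adding this element to $R$ increases $\kappa(S,T'-R)$.
\end{proof}

The next inequality is standard; see~\cite{Lovasz}.

\begin{LEM}\label{lem:levels}
Let $X_1,\ldots,X_m\subseteq V$, and let $D_r$ be the set of elements missed by at most $r$ of these sets. Then $\sum_{r=0}^{m-1}f(D_r)\le\sum_{a=1}^m f(X_a)$.
\end{LEM}
\begin{proof}
Replacing two incomparable sets by their union and intersection preserves each $D_r$, does not increase $\sum f(X_a)$, and increases $\sum\abs{X_a}^2$. So the process ends with a chain, which must be $D_0,\ldots,D_{m-1}$.
\end{proof}

\subsection{Good sets and witnesses}
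For $W\subseteq T-S$, a \emph{$W$-chain} in $[S,T]$ is a sequence $P_0\subseteq P_1\subseteq\cdots\subseteq P_m$ of sets in $[S,T]$, with $m\ge0$, such that
\begin{itemize}
\item $f(P_t)\le k$ for all $t$,
\item $P_0\cap W=\emptyset$ and $W\subseteq P_m$, and
\item each $P_t-P_{t-1}$ contains at most one element of $W$.
\end{itemize}
We call $W$ \emph{good} for $[S,T]$ if there is a $W$-chain in $[S,T]$, and a \emph{witness} for $[S,T]$ otherwise. Subsets of good sets are good. The set $T-S$ is good if and only if $S\to T$, and $\emptyset$ is good if and only if $\kappa(S,T)\le k$.

\begin{LEM}\label{lem:proj}
Let $W\subseteq T-S$ and define $g(X)=\min\{f(Z):Z\in[S,T],\ Z\cap W=X\}$ for $X\subseteq W$. Then $g$ is submodular, and it has path-width at most $k$ if and only if $W$ is good for $[S,T]$.
\end{LEM}
\begin{proof}
If $Z$ and $Z'$ attain $g(X)$ and $g(X')$, then $Z\cap Z'$ and $Z\cup Z'$ meet $W$ in $X\cap X'$ and $X\cup X'$. So $g$ is submodular. Intersecting a $W$-chain with $W$ gives a layout of $g$ of width at most $k$. Conversely, let $X_0,\ldots,X_m$ be the prefixes of such a layout, let $Z_t$ attain $g(X_t)$, and put $P_t=Z_0\cup\cdots\cup Z_t$. By induction and Lemma~\ref{lem:uncross}, $P_t$ attains $g(X_t)$. So the sets $P_t$ form a $W$-chain.
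\end{proof}

\begin{LEM}\label{lem:split}
Let $Z$ be a minimizer of $[S,T]$. A set $W\subseteq T-S$ is good for $[S,T]$ if and only if $W\cap Z$ is good for $[S,Z]$ and $W-Z$ is good for $[Z,T]$.
\end{LEM}
\begin{proof}
Given a $W$-chain, take its intersections and its unions with $Z$ and apply Lemma~\ref{lem:uncross}. For the converse, concatenate the two chains.
\end{proof}

\section{Closed sets}\label{sec:closed}

A set $X$ is \emph{reachable} if $\emptyset\to X$. From now on let $c=5^{k(k+1)}$. This section proves the following.

\begin{THM}\label{thm:helly}
If $V$ is not reachable, then some set of at most $c$ elements is contained in no reachable set. Dually, some set of at most $c$ elements meets every $Z$ with $Z\to V$.
\end{THM}

If $f(\emptyset)>k$, then no set is reachable and the first assertion is trivial. Otherwise, lowering $f(\emptyset)$ to $0$ preserves submodularity and reachability. \emph{So in this section we assume that $f(\emptyset)=0$.}

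A set $X$ is \emph{closed} if it is reachable and no reachable $Y\supsetneq X$ has $f(Y)\le f(X)$.

\subsection{Passing to a closed set of smaller value}

\begin{LEM}\label{lem:pred}
Let $Y$ be closed with $f(Y)=i\ge1$. Then there are a closed set $Y'\subsetneq Y$ with $f(Y')<i$ and an element $w\in Y-Y'$ such that
\[
Y'+w\to Y,\qquad \kappa(Y',Y)=f(Y'),\qquad \kappa(Y'+w,Y)=i.
\]
\end{LEM}
\begin{proof}
Choose $Y'$ maximal such that $\emptyset\to Y'\to Y$ and $f(Y')<i$; the empty set is a candidate. Let $w$ be the first element added in a chain showing $Y'\to Y$. If $Z$ is a minimizer of $[Y',Y]$ or of $[Y'+w,Y]$, then $\emptyset\to Z\to Y$ by Lemma~\ref{lem:uncross}. Hence $Z=Y'$ or $f(Z)\ge i$, which gives both equalities.

Suppose that $A\supsetneq Y'$ is reachable and $f(A)\le f(Y')$. The largest minimizer $Z$ of $[Y',A]$ properly contains $Y'$, because if $Y'$ is a minimizer, then so is $A$. By Lemma~\ref{lem:uncross}, $\emptyset\to Z\to Y\cup Z$ and $f(Y\cup Z)\le f(Y)$. As $Y$ is closed, $Z\subseteq Y$. Since $f(Z)\le f(Y')<i$, this contradicts the choice of $Y'$. So $Y'$ is closed.
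\end{proof}

The next lemma is the key step. It says that a closed set containing the part of $C$ in $Y'$, together with a few more elements, contains all of $C$. The number of extra elements is paid for by a drop in the value of $f$.

\begin{LEM}\label{lem:key}
Let $i\ge1$ and let $Y$ be closed with $f(Y)\le i$. There is a closed set $Y'\subseteq Y$ with $f(Y')\le i-1$ such that every $C\subseteq Y$ has a subset $B$ with the following properties.
\begin{enumerate}[(i)]
\item $\abs B\le 1+f(C)-f(C\cap Y')$.
\item If $X$ is closed, $f(X)\le i$, and $B\cup(C\cap Y')\subseteq X$, then $C\subseteq X$.
\end{enumerate}
\end{LEM}
\begin{proof}
If $f(Y)<i$, take $Y'=Y$ and $B=\emptyset$. Otherwise take $Y'$ and $w$ from Lemma~\ref{lem:pred}. Let $Y'=Q_0\subset Q_1\subset\cdots\subset Q_m=Y$ be sets of value at most $k$ with $Q_t=Q_{t-1}+e_t$ and $e_1=w$. Put $g_t=\kappa(Q_t\cap C,C)$, so that $g_0\le g_1\le\cdots\le g_m=f(C)$. Define
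\[
B=\{e_t\in C: t=1\text{ or }g_t>g_{t-1}\}.
\]
Since $Y'$ is a minimizer of $[Y',Y]$, every $Z\in[C\cap Y',C]$ satisfies $f(Z)\ge f(Z\cap Y')=f(C\cap Y')$ by Lemma~\ref{lem:uncross}. So $g_0=f(C\cap Y')$, and (i) follows.

Suppose that $X$ violates (ii), and let $t$ be least with $e_t\in C-X$. Then $Q_{t-1}\cap C\subseteq X$. As $e_t\notin B$, we have $t\ge2$ and $g_t=g_{t-1}$. Let $R$ be a minimizer of $[Q_t\cap C,C]$. Then $e_t\in R$, and $R$ is also a minimizer of $[Q_{t-1}\cap C,C]$.

Let $Q=Q_s$ with $t-1\le s\le m$. We have
\begin{align*}
f(Q\cup R)&\ge i &&\text{because }Q\cup R\in[Y'+w,Y],\\
f(X\cap Q\cap R)&\ge f(R) &&\text{because }X\cap Q\cap R\in[Q_{t-1}\cap C,C].
\end{align*}
Two applications of submodularity give
\[
f(X\cup(Q\cap R))\le f(X)+f(Q\cap R)-f(R)\le f(X)+f(Q)-i.
\]
The right side is at most $f(Q)\le k$, and it equals $f(X)$ when $Q=Y$. As $s$ runs from $t-1$ to $m$, the set $X\cup(Q_s\cap R)$ grows from $X$ to $X\cup R$ by at most one element at a time. Hence $X\cup R$ is reachable and $f(X\cup R)\le f(X)$. Since $e_t\in R-X$, this contradicts the assumption that $X$ is closed.
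\end{proof}

\subsection{Irredundant families}
Sets $X_1,\ldots,X_m$ are \emph{irredundant} if there are elements $y_1,\ldots,y_m$ such that $y_a\in X_b$ if and only if $a\ne b$.

\begin{PROP}\label{prop:irr}
If $X_1,\ldots,X_m$ are irredundant closed sets of value at most $i$, then $m\le5^{i(i+1)}$.
\end{PROP}
\begin{proof}
We use induction on $i$. If $X$ and $Y$ are closed sets of value $0$, then $X$ is a minimizer of $[\emptyset,V]$. By Lemma~\ref{lem:uncross}, $X\to X\cup Y$ and $f(X\cup Y)=0$, so $Y\subseteq X$. This settles $i=0$.

Let $i\ge1$, and let $X_a'\subseteq X_a$ be the closed set given by Lemma~\ref{lem:key}. Choose a minimal $J\subseteq\{1,\ldots,m\}$ with $\bigcap_{b\in J}X'_b=\bigcap_{a=1}^mX'_a$, where the empty intersection is $V$. We may assume that $J=\{1,\ldots,t\}$. By minimality, $X'_1,\ldots,X'_t$ are irredundant, so $t\le5^{(i-1)i}$.

Let $D_r$ be as in Lemma~\ref{lem:levels}. We claim that
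\begin{equation}\label{eq:count}
m-t\le r\bigl(f(D_r)+t(i+1)\bigr)\qquad\text{for all }r\ge1.
\end{equation}
Put $C_0=D_r\cap X_1\cap\cdots\cap X_t$ and $C_s=C_{s-1}\cap X'_s$ for $1\le s\le t$. As $f$ is nonnegative and submodular, $f(C_0)\le f(D_r)+ti$. Let $B_s$ be the set given by Lemma~\ref{lem:key} for $Y=X_s$ and $C=C_{s-1}$, and let $B=B_1\cup\cdots\cup B_t\subseteq D_r$. The bounds on $\abs{B_s}$ telescope, giving
\[
\abs B\le t+f(C_0)-f(C_t)\le f(D_r)+t(i+1).
\]
Let $a>t$ and suppose that $B\subseteq X_a$. By the choice of $J$, we have $C_t\subseteq X'_a\subseteq X_a$. Applying Lemma~\ref{lem:key}(ii) for $s=t,t-1,\ldots,1$ gives $C_0\subseteq X_a$. This is impossible, because $y_a\in C_0-X_a$. So each of the $m-t$ sets $X_a$ with $a>t$ misses an element of $B$. Each element of $B$ is missed at most $r$ times, and \eqref{eq:count} follows.

Let $\rho=3^{i+1}$, so that $\sum_{r=1}^\rho 1/r\ge i+1$. We may assume that $m>\rho$, as $\rho\le 5^{i(i+1)}$. By Lemma~\ref{lem:levels} and~\eqref{eq:count},
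\[
mi\ge\sum_{r=1}^{\rho}f(D_r)\ge(m-t)(i+1)-\rho t(i+1).
\]
Therefore $m\le(i+1)(\rho+1)t\le25^it\le5^{i(i+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
Let $G$ be a minimal set contained in no reachable set. For each $y\in G$, choose a maximal reachable set $X_y$ containing $G-y$. Then $X_y$ is closed, $f(X_y)\le k$, and $y\notin X_y$. So these sets are irredundant, and $\abs G\le c$ by Proposition~\ref{prop:irr}. The second assertion is the dual of the first.
\end{proof}

\section{Small witnesses}\label{sec:witness}

Let $L=(k+3)c^{k+2}$ and $N=L^{2k+2}=2^{O(k^4)}$.

\begin{LEM}\label{lem:step}
Let $s\ge1$ and $S\subseteq T$ with $S\not\to T$. Suppose that $[Z,T]$ has a witness of size at most $s$ whenever $S\subsetneq Z\subseteq T$ and $Z\not\to T$. Then $[S,T]$ has a witness of size at most $Ls$.
\end{LEM}
\begin{proof}
If $f(S)>k$, then Lemma~\ref{lem:basis} gives $R\subseteq T-S$ with $\abs R\le k+1$ and $\kappa(S,T-R)>k$, and $R$ is a witness. The case $f(T)>k$ is dual. So assume that $f(S),f(T)\le k$.

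Call $Z\in[S,T]$ \emph{dead} if $Z\not\to T$. By Theorem~\ref{thm:helly}, there is $G\subseteq T-S$ with $\abs G\le c$ such that every set in $[S,T-G]$ is dead. As $T$ is not dead, $G\ne\emptyset$. As $S$ is dead and $f(S)\le k$, the set $S+w$ is dead for every $w\in G$.

For each dead $Z\neq S$, fix a witness $W_Z\subseteq T-Z$ for $[Z,T]$ of size at most $s$. Apply Theorem~\ref{thm:helly} to the function that Lemma~\ref{lem:proj} associates with $W_Z$ and $[Z,T]$. We obtain $H_Z\subseteq W_Z$ with $\abs{H_Z}\le c$ and the following property.
\begin{itemize}
\item[($*$)] If $Q_0\subseteq\cdots\subseteq Q_r$ are sets in $[Z,T]$ of value at most $k$, each step adds at most one element of $W_Z$, and $W_Z\subseteq Q_r$, then $Q_0$ meets $H_Z$.
\end{itemize}

For a nonempty $F\subseteq T-S-G$, let $Z(F)$ be the largest minimizer of $[S\cup F,T-G]$. This set is dead and differs from $S$. Define
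\begin{align*}
\mathcal F_1&=\{\{x\}: w\in G,\ x\in H_{S+w}-G\},\\
\mathcal F_{d+1}&=\{F+x: F\in\mathcal F_d,\ x\in H_{Z(F)}-G\},\\
W&=G\cup\bigcup_{w\in G}W_{S+w}\cup\bigcup_{d=1}^{k+1}\ \bigcup_{F\in\mathcal F_d}W_{Z(F)}.
\end{align*}
Since $\abs{\mathcal F_d}\le c^{d+1}$, we have $\abs W\le Ls$. We show that $W$ is a witness for $[S,T]$.

Suppose that $P_0,\ldots,P_m$ is a $W$-chain in $[S,T]$. Let $P_t$ be its first set that meets $G$. Then $t\ge1$, the set $P=P_{t-1}$ avoids $G$, and $P_t-P$ contains a single element $w$ of $W$, which is in $G$. By ($*$) for $S+w$, the set $P_t$ contains some $x\in H_{S+w}$. As $x\in W$ and $x\ne w$, we have $x\in P$. So $P$ contains a member of $\mathcal F_1$.

Now suppose that $P$ contains $F\in\mathcal F_d$ with $d\le k+1$, and let $Z=Z(F)$. By Lemma~\ref{lem:uncross}, the sets $P_{t-1}\cup Z,\ldots,P_m\cup Z$ have value at most $k$. By ($*$), $P\cup Z$ contains some $x\in H_Z$. As $x\notin Z$, we have $x\in P$, so $P$ contains $F+x\in\mathcal F_{d+1}$. Moreover $x$ is in no minimizer of $[S\cup F,T-G]$, and therefore
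\[
\kappa(S\cup F+x,T-G)>\kappa(S\cup F,T-G).
\]
After $k+1$ such steps we find $F\subseteq P$ with $f(P)\ge\kappa(S\cup F,T-G)\ge k+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:witness}]
By Lemma~\ref{lem:proj}, it suffices to prove the following for $j=k+1,k,\ldots,0$: if $S\subseteq T$, $S\not\to T$, and $\kappa(S,T)\ge j$, then $[S,T]$ has a witness of size at most $L^{2(k+1-j)}$. For $j=k+1$, the empty set is a witness.

Let $j\le k$ and use induction on $\abs{T-S}$. Suppose that some $Z\in[S,T]$ other than $S$ and $T$ has $f(Z)=j$. Then $Z$ is a minimizer, and $S\not\to Z$ or $Z\not\to T$. By Lemma~\ref{lem:split}, a witness for either of these intervals is a witness for $[S,T]$, and we are done.

Otherwise $\kappa(Z,Z')\ge j+1$ whenever $S\subsetneq Z\subseteq Z'\subsetneq T$. If also $Z\not\to Z'$, then $[Z,Z']$ has a witness of size at most $s=L^{2(k-j)}$. By the dual of Lemma~\ref{lem:step}, each $[Z,T]$ with $S\subsetneq Z\subseteq T$ and $Z\not\to T$ has a witness of size at most $Ls$. By Lemma~\ref{lem:step}, $[S,T]$ has one of size at most $L^2s$.
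\end{proof}

\section{An algorithm}\label{sec:alg}

Let $\mu$ assign a positive rational weight to each element of $V$. Our first goal is a good set containing almost all of the weight. Put $K=2(k+3)^{2k+2}$.

\subsection{Finding an early element}
A small random sample would contain an element near the beginning of an unknown layout. To avoid randomness, we settle for an element that can be \emph{moved} near the beginning. We find one by the merge-and-reduce method of Matou\v sek~\cite{Matousek}, using the following standard case of Raghavan's pessimistic estimators~\cite{Raghavan}.

\begin{LEM}\label{lem:sample}
Let $\nu$ be a rational probability distribution on a finite set $U$, let $\mathcal F$ be a nonempty family of subsets of $U$, let $0<\delta\le1/2$ be rational, and let $q\ge\delta^{-2}\ln\abs{\mathcal F}$ be a positive integer. In time polynomial in $q$ and the input size, we can find $x_1,\ldots,x_q\in U$ such that each $F\in\mathcal F$ contains at least $(\nu(F)-2\delta)q$ terms of this sequence.
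\end{LEM}
\begin{proof}
Let $n_t(F)$ count the terms among $x_1,\ldots,x_t$ that lie in $F$, and let
\[
\Phi_t=\sum_{F\in\mathcal F}(1-\delta)^{n_t(F)}(1-\delta\nu(F))^{-t}.
\]
If $x_{t+1}$ is drawn from $\nu$, then $\Phi_{t+1}$ has expectation $\Phi_t$. So we can choose the terms greedily with $\Phi_q\le\abs{\mathcal F}$. As $\ln(1-\delta)\ge-\delta-\delta^2$, we get $(\delta+\delta^2)n_q(F)\ge\delta\nu(F)q-\ln\abs{\mathcal F}$. The bound follows, since $n_q(F)\le q$.
\end{proof}

We say that $P$ \emph{absorbs} $Z$ if $f(Q\cup Z)\le f(Q)$ for all $Q\supseteq P$. Every set absorbs itself, and a union of sets absorbed by $P$ is absorbed by $P$.

\begin{PROP}\label{prop:net}
Suppose that $\mu(V)=1$, and let $0<\alpha\le1$ be rational. For some $q=O((k+1)^3\alpha^{-2}\log(n+1))$, we can compute in time $q^{O(k+1)}n^{O(1)}$ a set $G$ of at most $q$ elements with the following property. Every $P$ with $f(P)\le k$ and $\alpha\le\mu(P)\le2\alpha$ absorbs a set $Z$ with $\mu(Z)\le K\alpha$ and $Z\cap G\ne\emptyset$.
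\end{PROP}
\begin{proof}
Let $\delta=\alpha/(4k+4)$, $q=\lceil\delta^{-2}\rceil(k+1)\lceil\log_2(n+1)\rceil$, and $b=\lceil n^{1/(k+1)}\rceil$. Let $\alpha_r=2\alpha(k+3)^{2r}$, so that $\alpha_{k+1}=K\alpha$. For the analysis, fix $P$ as in the statement. Let $A_r$ be the union of all sets of weight at most $\alpha_r$ that $P$ absorbs. Then $P\subseteq A_0$.

For $0\le r\le k$, put $\beta=(k+3)\alpha_r$ and define
\[
h_r(X)=\min_{Z\supseteq X}\bigl(f(Z)+\mu(Z)/\beta\bigr),\qquad
\spa_r(X)=\{x:h_r(X+x)<h_r(X)+1\}.
\]
These do not depend on $P$ and can be computed in polynomial time.

\smallskip
\noindent\emph{Claim. For every $U\subseteq V$ there is $X\subseteq U$ with $\abs X\le k$ and $A_r\cap U\subseteq\spa_r(X)\subseteq A_{r+1}$.}
\smallskip

If $X\subseteq A_r$ and $\abs X\le k+1$, then $P$ absorbs a set $Y\supseteq X$ of weight at most $\abs X\alpha_r$. Hence
\begin{equation}\label{eq:h}
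h_r(X)\le f(P\cup Y)+\mu(P\cup Y)/\beta\le k+\tfrac{k+2}{k+3}<k+1.
\end{equation}
Starting from $X=\emptyset$, repeatedly add to $X$ an element of $(A_r\cap U)-\spa_r(X)$. Each addition increases $h_r(X)$ by at least $1$. By~\eqref{eq:h}, we stop with $\abs X\le k$ and $A_r\cap U\subseteq\spa_r(X)$. Let $Y$ be as above for this $X$.

Let $x\in\spa_r(X)$ and let $Z$ attain $h_r(X+x)$. By~\eqref{eq:h}, $\mu(Z)<(k+2)\beta$. For $Z'\in[X,Z]$ we have
\[
f(Z')+\mu(Z)/\beta\ge h_r(X)>f(Z)+\mu(Z)/\beta-1.
\]
As $f$ is integer-valued, $Z$ is a minimizer of $[X,Z]$. By Lemma~\ref{lem:uncross}, $f(Q\cup Y\cup Z)\le f(Q\cup Y)\le f(Q)$ for all $Q\supseteq P$. So $P$ absorbs $Y\cup Z$, which contains $x$ and has weight at most $(k+(k+2)(k+3))\alpha_r\le\alpha_{r+1}$. This proves the claim.

We now compute probability distributions $\nu_0=\mu,\nu_1,\ldots,\nu_{k+1}$ such that the support of $\nu_r$ has at most $qb^{k+1-r}$ elements. Given $\nu_r$, split its support into at most $b^{k-r}$ nonempty groups of size at most $qb$. For each group $U$, apply Lemma~\ref{lem:sample} to $\nu_r$ conditioned on $U$ and to the family
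\[
\mathcal F=\{\spa_r(X)\cap U: X\subseteq U,\ \abs X\le k\},
\]
which has at most $(n+1)^k$ members. Let $\nu_{r+1}$ give mass $\nu_r(U)/q$ to each of the $q$ resulting terms. By the claim,
\[
\nu_{r+1}(A_{r+1}\cap U)\ge\nu_r(A_r\cap U)-2\delta\nu_r(U).
\]
Summing over all groups and all $r$ gives $\nu_{k+1}(A_{k+1})\ge\alpha-2(k+1)\delta>0$. So the support $G$ of $\nu_{k+1}$ is as required. For each group we enumerate at most $(qb+1)^k\le(4q)^kn$ sets $X$, which gives the time bound.
\end{proof}

\subsection{Laying out most of the weight}
Let $\loss(S,T)$ be the minimum of $\mu(T-S-W)$ over all sets $W$ that are good for $[S,T]$, and let it be $\infty$ if there is none. Set
\[
D=2K+3,\qquad\varepsilon=1/(2ND^{2k+2}),
\]
so that $1/\varepsilon=2^{O(k^4)}$.

\begin{LEM}\label{lem:list}
Let $S\subsetneq T$, $f(S)\le k$, $\sigma=\mu(T-S)$, and $\ell=\loss(S,T)$. In time $2^{O(k^5)}n^{O(1)}$ we can compute $G\subseteq T-S$ of size at most $p=2^{O(k^4)}\log(n+1)$ such that either $\ell\ge(1-\varepsilon)\sigma$, or
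\[
\loss(S+w,T)\le(K+1)(\ell+2\varepsilon\sigma)\quad\text{for some }w\in G.
\]
\end{LEM}
\begin{proof}
Apply Proposition~\ref{prop:net} to the interval $[S,T]$ with the weights $\mu/\sigma$, for every $\alpha\le1$ of the form $2^t\varepsilon$ with an integer $t\ge0$. Let $G$ consist of the resulting sets and all elements of $T-S$ of weight at least $\varepsilon\sigma$. The time bound follows from the inequality $(\ln x)^d\le d^dx$ for $x,d\ge1$.

Let $W$ attain $\ell$ and fix a $W$-chain. We may assume that $\mu(W)>\varepsilon\sigma$. Let $P$ be the first set of the chain with $\mu(P\cap W)\ge\varepsilon\sigma$, and let $x$ be the element of $W$ added in the step that produces $P$. If $\mu(x)\ge\varepsilon\sigma$, then $x\in G$. The part of the chain starting at $P$ shows that $W-P$ is good for $[S+x,T]$, so $\loss(S+x,T)\le\ell+\varepsilon\sigma$.

Otherwise $\mu(P\cap W)\le2\varepsilon\sigma$, and so $\varepsilon\sigma\le\mu(P-S)\le\ell+2\varepsilon\sigma$. Take $\alpha$ with $\alpha\sigma\le\mu(P-S)\le2\alpha\sigma$. We obtain $Z\subseteq T-S$ containing some $w\in G$ such that $\mu(Z)\le K(\ell+2\varepsilon\sigma)$ and $f(Q\cup Z)\le f(Q)$ for all $Q\in[P,T]$. Add $Z$ to each set of the chain from $P$ on. This shows that $W-P-Z$ is good for $[S+w,T]$, and the bound follows.
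\end{proof}

The procedure \textsc{most}$(S,T)$ works as follows.
\begin{enumerate}[(1)]
\item If $\kappa(S,T)>k$, then fail. Otherwise, if $S=T$, return $\emptyset$.
\item If $[S,T]$ has a minimizer $Z\notin\{S,T\}$, return $\textsc{most}(S,Z)\cup\textsc{most}(Z,T)$.
\item Otherwise, if $S$ is a minimizer, compute $G$ by Lemma~\ref{lem:list} and call $\textsc{most}(S+w,T)$ for each $w\in G$. Return the heaviest among $\emptyset$ and the sets $\textsc{most}(S+w,T)+w$ from the calls that did not fail.
\item Otherwise $T$ is the only minimizer. Perform the dual of (3), with calls $\textsc{most}(S,T-w)$.
\end{enumerate}
Step (2) is implemented by minimizing $f$ on $[S+x,T-y]$ for all distinct $x,y\in T-S$.

\begin{PROP}\label{prop:most}
The call $\textsc{most}(\emptyset,V)$ takes time $2^{O(k^5)}n^{O(1)}$. If it does not fail, then it returns a good set $W$ for $[\emptyset,V]$. If $\emptyset\to V$, then it does not fail and $\mu(V-W)\le\mu(V)/(2N)$.
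\end{PROP}
\begin{proof}
A call fails only if $\kappa(S,T)>k$. The set returned in (2) is good by Lemma~\ref{lem:split}. In (3) we have $f(S)\le k$, so putting $S$ in front of a $W'$-chain in $[S+w,T]$ gives a $(W'+w)$-chain in $[S,T]$. Step (4) is dual.

Call an execution of (3) or (4) a \emph{branching}. Along a path of the recursion, $\kappa(S,T)$ never decreases. It increases after (4). After (3), either it increases or $T$ is the only minimizer, in which case the next call stops at (1) or executes (4). So each path has at most $2k+2$ branchings. By induction, a call with $\abs{T-S}=s\ge1$ and at most $d$ branchings on each path generates at most $(2s-1)(p+1)^d$ calls, including itself. Since $(p+1)^{2k+2}\le2^{O(k^5)}n$, the time bound follows.

We claim that a call with at most $d$ branchings on each path, unless it fails, returns $W$ with
\[
\mu(T-S-W)\le D^d\bigl(\loss(S,T)+\varepsilon\mu(T-S)\bigr).
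\]
We use induction on $\abs{T-S}$; the case $S=T$ is trivial. In (2), both sides are additive by Lemma~\ref{lem:split}. In (3), use the notation of Lemma~\ref{lem:list}. If $\ell\ge(1-\varepsilon)\sigma$, then even $W=\emptyset$ satisfies the bound. Otherwise, the call for the element $w$ given by the lemma does not fail, and it leaves out weight at most
\[
D^{d-1}\bigl((K+1)(\ell+2\varepsilon\sigma)+\varepsilon\sigma\bigr)\le D^d(\ell+\varepsilon\sigma).
\]
Step (4) is dual, so the claim holds. If $\emptyset\to V$, then $\loss(\emptyset,V)=0$, and the claim with $d=2k+2$ finishes the proof.
\end{proof}

\subsection{Reweighting}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\ge1$. We first decide whether $\emptyset\to V$. Start with all weights equal to $1$, and perform $R=6N\lceil\log_2n\rceil+1$ rounds. In each round, run $\textsc{most}(\emptyset,V)$. If it fails or returns $W$ with $\mu(V-W)>\mu(V)/(2N)$, answer NO. Otherwise double the weight of every element of $V-W$. If all rounds are completed, answer YES.

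The answer NO is correct by Proposition~\ref{prop:most}. Each round multiplies $\mu(V)$ by at most $1+1/(2N)$. So $\mu(V)\le ne^{R/(2N)}$ throughout, and all weights have $O(\log(n+1))$ bits.

Suppose that we answer YES although $\emptyset\not\to V$. By Theorem~\ref{thm:witness} and Lemma~\ref{lem:proj}, there is a witness $W^*$ with $\abs{W^*}\le N$. No good set contains $W^*$, so every round doubles the weight of some element of $W^*$. Thus $2^{R/N}\le ne^{R/(2N)}$. As $\ln2-\frac12>\frac16$, this gives $R\le6N\ln n$, a contradiction.

To construct a layout when $\emptyset\to V$, start with $P=\emptyset$. While $P\ne V$, apply the decision algorithm to the intervals $[P+v,V]$ to find $v\notin P$ with $P+v\to V$, and append $v$ to the layout and to $P$. This takes at most $n^2$ further decisions.
\end{proof}

\section{Application to subspace arrangements and matroids}\label{sec:matroid}

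\subsection{Algorithms}
The path-width of a matroid $M$ on $E$ with rank function $r$ is that of $\lambda_M(X)=r(X)+r(E-X)-r(E)$. The path-width of subspaces $V_1,\ldots,V_n$ is that of $X\mapsto\dim\bigl((\sum_{i\in X}V_i)\cap(\sum_{i\notin X}V_i)\bigr)$. Both functions are nonnegative and submodular. The first can be evaluated with $O(n)$ independence queries, and the second by Gaussian elimination. So Theorem~\ref{thm:main} gives the following.

\begin{COR}
We can find a linear layout of width at most $k$, or report that there is none,
\begin{enumerate}[(i)]
\item for an $n$-element matroid given by an independence oracle, in time $2^{O(k^5)}n^{O(1)}$;
\item for $n$ subspaces of $\F^d$ spanned by $m$ given vectors in total, over an arbitrary field $\F$, with $2^{O(k^5)}(n+m+d)^{O(1)}$ steps and field operations.
\end{enumerate}
\end{COR}

\subsection{Excluded minors}
To pass from a projection to a minor, we must preserve several connectivities at once. Questions of this kind were studied by Huynh and van Zwam~\cite{HZ} and by Chen and Whittle~\cite{CW}. We prove directly the variant that we need.

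\begin{proof}[Proof of Theorem~\ref{thm:minors}]
Let $M$ be an excluded minor on $E$ and let $f=\lambda_M$. Take $W$ from Theorem~\ref{thm:witness}. Call $(Q,R)$ a \emph{pair} if $Q$ and $R$ are disjoint subsets of $W$, each of size at most $k+1$, with $\kappa(Q,E-R)>k$. There are at most $(N+1)^{2k+2}$ pairs.

Fix $e\in E-W$. For $X\subseteq E-e$, put $\overline X=E-e-X$ and $\delta_e(X)=r(X+e)-r(X)\in\{0,1\}$. The function $\delta_e$ is nonincreasing, and the rank formulas for minors give
\begin{gather}
f(X+e)-f(X)=\delta_e(X)-\delta_e(\overline X),\label{eq:marg}\\
f(X)-\lambda_{M\setminus e}(X)=\delta_e(\overline X)-\delta_e(E-e),\qquad
f(X)-\lambda_{M/e}(X)=\delta_e(\emptyset)-\delta_e(X).\label{eq:minor}
\end{gather}

Let $M'$ be $M\setminus e$ or $M/e$, and take a layout of $M'$ of width at most $k$. Some prefix $A$ has $f_W(A\cap W)>k$. By Lemma~\ref{lem:basis} and its dual, there is a pair $(Q,R)$ with $Q\subseteq A\subseteq E-R$. Thus $f(A)$ and $f(A+e)=f(\overline A)$ exceed $k$, whereas $\lambda_{M'}(A)=\lambda_{M'}(\overline A)\le k$. By~\eqref{eq:minor} for $A$ and $\overline A$, both $A$ and $A+e$ have value $k+1$, so they are minimizers of $[Q,E-R]$. Moreover $\delta_e(A)=\delta_e(\overline A)$, and this value is $1$ if $M'=M\setminus e$ and $0$ if $M'=M/e$.

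We show that the same situation occurs in any maximal chain of minimizers of $[Q,E-R]$. Such a chain has consecutive members $Z\subsetneq Z'$ with $e\in Z'-Z$. The minimizers $(A\cup Z)\cap Z'$ and $((A+e)\cup Z)\cap Z'$ differ exactly in $e$, so $Z'=Z+e$. For $I=A\cap Z$, both $I$ and $I+e$ are minimizers. By~\eqref{eq:marg}, each $X\in\{A,Z\}$ satisfies
\[
\delta_e(I)\ge\delta_e(X)=\delta_e(\overline X)\ge\delta_e(\overline I)=\delta_e(I).
\]
Hence $\delta_e(Z)=\delta_e(\overline Z)=\delta_e(A)$.

Assign to each $e\in E-W$ the two pairs obtained from $M\setminus e$ and $M/e$. Suppose that more than $(2k+2)^2$ elements receive the same $(Q,R)$ and $(Q',R')$. Fix maximal chains of minimizers of $[Q,E-R]$ and of $[Q',E-R']$. By the Erd\H os--Szekeres theorem, $2k+3$ of these elements are added in the same order or in opposite orders along the two chains. Exchanging $Q'$ with $R'$ and complementing the second chain if necessary, we may assume that both chains add them in the order $e_1,\ldots,e_{2k+3}$.

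Let $A_t$ and $B_t$ be the members of the first and second chain to which $e_t$ is added, and let $U_t=A_t\cup B_t$. Then $\delta_{e_t}(U_t)\le\delta_{e_t}(B_t)=0$ and $\delta_{e_t}(\overline{U_t})\ge\delta_{e_t}(\overline{A_t})=1$. By~\eqref{eq:marg}, $f(U_t+e_t)=f(U_t)-1$. Applying Lemma~\ref{lem:uncross} to $A_{t+1}$ and then to $B_{t+1}$ gives $f(U_{t+1})\le f(U_t+e_t)$. Since $f(U_1)\le2k+2$, we get $f(U_{2k+3}+e_{2k+3})<0$, a contradiction. Therefore
\[
\abs E\le N+(2k+2)^2(N+1)^{4k+4}=2^{O(k^5)}.\qedhere
\]
\end{proof}

\section{Application to directed path-width and directed cutwidth}\label{sec:digraph}

For a set $X$ of vertices of a digraph, let $N^-(X)$ be the set of vertices outside $X$ with an arc into $X$. The function $\abs{N^-(X)}=\abs{X\cup N^-(X)}-\abs X$ is submodular. Its path-width is the \emph{directed vertex separation number}, which equals the directed path-width by a theorem of Yang and Cao~\cite{YC}. The number of arcs entering $X$ is also submodular, and its path-width is by definition the \emph{directed cutwidth}. So Theorem~\ref{thm:main} applies to both.

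\begin{COR}
For an $n$-vertex digraph and an integer $k$, we can decide in time $2^{O(k^5)}n^{O(1)}$ whether its directed path-width is at most $k$, and if so find a vertex ordering certifying this. The same holds for directed cutwidth.
\end{COR}

\section{Discussions}\label{sec:disc}

Some exponential dependence on $k$ is necessary in Theorem~\ref{thm:main}, even for matroids. For $k\ge1$, the uniform matroid $U_{k+1,2k+2}$ has path-width $k+1$. Turning any one of its bases into a circuit-hyperplane gives a matroid of path-width at most $k$, and the two matroids differ on a single independence query. So a deterministic algorithm needs at least $\binom{2k+2}{k+1}$ queries. We have not closed the gap between this bound and ours, nor have we tried to optimize the exponent of $n$.

\begin{QUE}
Can the problem of Section~\ref{sec:intro} be solved in time $2^{O(k)}n^{O(1)}$, or at least in time $2^{O(k^2)}n^{O(1)}$, as is known for branch-width~\cite{KO}?
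\end{QUE}

Our algorithm uses Theorem~\ref{thm:witness} only through the value of $N$, and it runs in time $(N(k+2)^{k+1})^{O(k+1)}n^{O(1)}$ for any valid value. A positive answer to the next question would therefore give the running time $2^{O(k^2\log k)}n^{O(1)}$, and the bound $2^{O(k^2)}$ in Theorem~\ref{thm:minors}.

\begin{QUE}
Does Theorem~\ref{thm:witness} hold with $N=2^{O(k)}$?
\end{QUE}

\end{document}
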